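\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\subsec}[1]{\bigskip\noindent{\it #1}\par\nobreak\smallskip\noindent}

\newtheorem*{MainA}{Theorem A}
\newtheorem*{MainB}{Theorem B}
\newtheorem*{MainC}{Theorem C}
\newtheorem*{MainB1}{Theorem B.1}
\newtheorem*{MainB2}{Theorem B.2}
\newtheorem*{MainC1}{Theorem C.1}
\newtheorem*{MainC2}{Theorem C.2}
\newtheorem*{CorD}{Corollary D}
\newtheorem*{Weil}{Weil Theorem}
\newtheorem*{Marg}{Margulis Theorem}
\newtheorem*{quest}{Question}
\newtheorem{lemma}{Lemma}

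\begin{document}

\title{Linearity of groups of polynomial automorphisms
and the birational Zimmer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in $SL(n,F)$, where $F$ is a local field.
We show that any action of $\Gamma$ by polynomial automorphisms of
$K^d$, or by birational transformations of a $d$-dimensional variety,
has bounded degree when $d<n$. The ground field is arbitrary and
$\Gamma$ may be cocompact. We deduce the birational Zimmer conjecture:
a lattice in a simple group of rank $r\geq 2$ has no birational action
with infinite image in dimension $<r$. The proof rests on a linearity
criterion, which is a form of Kazhdan's property in $d$ variables.
\end{abstract}

\section*{Introduction}

Let $K$ be a field and let $\Aut\,K^d$ be the group of polynomial
automorphisms of $K^d$. A subgroup $\Gamma\subset\Aut\,K^d$ is called
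{\it bounded} if the degrees of its elements are bounded. In that case
the $\Gamma$-translates of the coordinates span a finite dimensional
space, so $\Gamma$ is linear over $K$. More generally, let $X$ be an
irreducible projective variety of dimension $d$ over an algebraically
closed field $k$, and let $H$ be an ample divisor. The {\it degree} of
a birational transformation $\gamma\in\Bir\,X$ is
$$\deg\gamma=\gamma^*H\cdot H^{d-1},$$
and bounded subgroups of $\Bir\,X$ are defined in the same way. By a
theorem of Weil, they lie in algebraic groups.

Mathieu \cite{M1}\cite{M2} showed that $\Aut\,K^2$ contains large
linear subgroups, and that in characteristic zero it contains finitely
generated nonlinear ones. Thus these groups cannot be studied by simply
quoting the theory of linear groups. In dimension two, the substitute is
the action of $\Aut\,K^2$ on a tree, or of $\Bir\,X$ on a hyperbolic
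space. For instance, Cantat \cite{C1} used the latter to prove that
Kazhdan subgroups are bounded. The aim of this paper is a boundedness
criterion which holds in every dimension.

Let $F$ be a local field, let $\bG$ be a connected absolutely almost
simple $F$-group and set $G=\bG(F)$. Let $r$ be the $F$-rank of $\bG$,
and let $n(G)$ be the largest $n$ for which there is a nontrivial
$F$-morphism $SL_n\to\bG$. We always have $n(G)\geq r$, and $n(G)=r+1$
for $G=SL(r+1,F)$. Our first result is

\begin{MainA}
Let $\Gamma$ be a lattice in $G$ and let $d<n(G)$. For any field $K$,
and for any variety $X$ of dimension $d$, every morphism
$\Gamma\to\Aut\,K^d$ or $\Gamma\to\Bir\,X$ has a bounded image.
\end{MainA}

For $G=SL(n,F)$ the condition $d<n$ cannot be weakened, see Section
7.2. Combining Theorem A with Margulis superrigidity, we get

\begin{MainB}
Assume $r\geq 2$. Let $\Gamma$ be a lattice in $G$ and let
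$\Gamma\to\Bir\,X$ be a morphism with infinite image.

(B.1) We have $\dim X\geq r$.

(B.2) Assume that $G=SL(r+1,F)$, $\dim X=r$ and $\ch k=0$. Then the
action is birationally conjugate to an action on $\P^r$ by projective
transformations.
\end{MainB}

Assertion B.1 is the birational form of Zimmer's conjecture, see
\cite[Section 8]{C2} and \cite{CX}. For surfaces it is due to
D\'eserti \cite{De} and Cantat \cite{C1}. For regular actions on compact
K\"ahler manifolds it was proved by Cantat and Zeghib \cite{CZ}, and for
smooth actions on compact manifolds see Brown, Fisher and Hurtado
\cite{BFH}. The closest earlier result is due to Cantat and Xie
\cite{CX}. They proved Theorem B for complex varieties and
non-cocompact arithmetic lattices, by a $p$-adic method which uses the
congruence subgroup property. To our knowledge, the cocompact case was
open in dimension $\geq 3$, even for $\Aut\,\C^3$, and so was the case
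of finite characteristic. Our proof uses neither the congruence subgroup
property nor unipotent elements of $\Gamma$.

Theorem A comes from a purely group theoretical property. A function
$\Phi$ of $m$ variables on a group is called a {\it Hodge function} if it
is symmetric, left invariant, and conditionally negative in each pair of
variables, see Section 1.1. The group has {\it property $\cH_m$} if all
its Hodge functions of $m$ variables are bounded. For countable groups,
$\cH_2$ is Kazhdan's property (T), by the Delorme-Guichardet theorem.

\begin{MainC}
(C.1) Let $d\geq 2$. A group with property $\cH_d$ has a bounded image
in $\Aut\,K^d$, and in $\Bir\,X$ when $\dim X=d$. In particular, a
subgroup of $\Aut\,K^d$ with property $\cH_d$ is linear over $K$.

(C.2) If $2\leq m<n(G)$, then $G$ and its lattices have property $\cH_m$.
\end{MainC}

For $d=2$, Assertion C.1 is Cantat's theorem quoted above. The main work
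is the proof of C.2. For polynomial automorphisms we obtain the
following optimal statement.

\begin{CorD}
Let $\Gamma$ be a lattice in $SL(n,\R)$, with $n\geq 3$, and let $K$ be
any field. If $d<n$, every morphism $\Gamma\to\Aut\,K^d$ has a finite
image.
\end{CorD}

For groups of other types, we do not expect the bound of Theorem B.1 to
be the best one. We leave open the following

\begin{quest}
Does $G$ have property $\cH_r$ for every type of root system? In
Theorem B, is $\dim X$ at least the smallest dimension of a flag variety
of $\bG$?
\end{quest}

Section 1 attaches a quasi-distance to each Hodge function. In Section
2, the Hodge index theorem is used to prove Theorem C.1. Section 3
contains the key equicontinuity lemma, and Section 4 deduces that
$SL(m+1,F)$ has property $\cH_m$. Theorems C.2 and A are proved in
Section 5, Theorem B in Section 6 and Corollary D in Section 7.

Several ideas are borrowed. The conditional negativity of the logarithm
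of a Lorentzian form goes back to \cite{FH}. The quasi-distance is
modelled on the functionals $I$ and $J$ of pluripotential theory
\cite{BBEGZ}. For $m=2$, our equicontinuity lemma is a soft version of
an estimate of Lafforgue \cite{Laf}, and its proof by repeated
Cauchy-Schwarz inequalities is in the spirit of additive combinatorics.
A different higher Kazhdan property, defined by cohomology, was studied
by Bader and Sauer \cite{BS}. It is not used here.

\section{Hodge Functions}

In this section, $G$ is any locally compact group and $m\geq 2$ is an
integer. The letter $\kappa$ denotes a constant $\geq 1$ which depends
only on $m$.

\subsec{1.1 Definition}
A {\it Hodge function of degree $m$} is a Borel function
$\Phi:G^m\to\R$, bounded on compact sets, such that

(i) $\Phi$ is symmetric,

(ii) $\Phi(gg_1,\dots,gg_m)=\Phi(g_1,\dots,g_m)$ for any $g\in G$, and

(iii) $\sum_{i,j}c_ic_j\Phi(h_i,h_j,g_3,\dots,g_m)\leq 0$ for any
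finite family $(h_i)$ in $G$, any $g_3,\dots,g_m\in G$ and any real
numbers $c_i$ with $\sum c_i=0$.

\noindent The group $G$ has {\it property $\cH_m$} if every such function
is bounded.

\subsec{1.2 Extension to measures}
Let $\cP=\cP(G)$ be the convex set of compactly supported probability
measures on $G$. The group $G$ acts on $\cP$ by left translations. We
write $\delta_g$ for a Dirac measure, $*$ for the convolution and
$\|\cdot\|$ for the total variation norm.

A Hodge function $\Phi$ extends by integration to a symmetric
$G$-invariant multilinear form on compactly supported signed measures.
For $x\in\cP$, set
$$f(x)=\Phi(x,\dots,x).$$

\begin{lemma}\label{concave}
(i) For $Z\in\cP^{m-2}$, the form
$q_Z(\phi,\psi)=-\Phi(\phi,\psi,Z)$ is positive semidefinite on the
measures of total mass zero.

(ii) The function $f$ is concave on $\cP$.

(iii) We have $m\,\Phi(x_1,\dots,x_m)\geq f(x_1)+\dots+f(x_m)$ for any
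$x_i\in\cP$.
\end{lemma}

\begin{proof}
(i) It is enough to consider $\phi=x-y$ with $x,y\in\cP$. Choose
independently $M$ random points with law $x$ and $M$ with law $y$, and
let $\phi_M$ be the difference of the two empirical measures. By
definition $q_Z(\phi_M,\phi_M)\geq 0$, and the expectation of this number
is $q_Z(\phi,\phi)+O(1/M)$.

(ii) The second derivative of $f$ at $x$ in a direction $\phi$ is
$m(m-1)\Phi(\phi,\phi,x,\dots,x)$, which is $\leq 0$.

(iii) Set $\Phi'(x_1,\dots,x_m)=m\,\Phi(x_1,\dots,x_m)-\sum f(x_i)$. By
(i) we have
$$2\Phi'(x,y,Z)\geq\Phi'(x,x,Z)+\Phi'(y,y,Z).$$
Consider the minimum of $\Phi'$ on the $m$-tuples with entries in
$\{x_1,\dots,x_m\}$. If it is reached at $(x,y,Z)$, it is also reached at
$(x,x,Z)$. Hence it is reached at a constant tuple, where $\Phi'=0$.
\end{proof}

\subsec{1.3 The quasi-distance $D$}
For $x,y\in\cP$, set
\begin{align*}
D(x,y)&=f(y)+m\,\Phi(x-y,y,\dots,y)-f(x),\\
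J(x,y)&=f\bigl(\tfrac{x+y}2\bigr)-\tfrac12\bigl(f(x)+f(y)\bigr).
\end{align*}
These functions are $G$-invariant, and they are nonnegative by concavity.
The sum $D(x,y)+f(x)$ is affine in $x$. So for any average
$\bar x=\int x_t\,d\nu(t)$ we have
\begin{equation}\label{mean}
\int D(x_t,y)\,d\nu(t)=D(\bar x,y)+\Bigl(f(\bar x)-\int f(x_t)\,d\nu(t)\Bigr).
\end{equation}
For $y=\bar x$, this shows that the last bracket is equal to
$\int D(x_t,\bar x)\,d\nu(t)$. In particular it is nonnegative, and $D$
is convex in its first variable.

\begin{lemma}\label{quasi}
For $x,y,z\in\cP$ we have

(i) $D(x,y)\leq\kappa\,J(x,y)$ and $D(x,y)\leq\kappa\,D(y,x)$, and

(ii) $D(x,z)\leq\kappa\,\bigl(D(x,y)+D(y,z)\bigr)$.
\end{lemma}

\begin{proof}
Let $\psi(s)$ be the second derivative of $-f(y+s(x-y))$. It is a
polynomial of degree $\leq m-2$, nonnegative on $[0,1]$. The numbers
$D(x,y)$, $D(y,x)$ and $J(x,y)$ are the integrals of $|\psi|$ over
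$[0,1]$ with the weights $1-s$, $s$ and $\frac12\min(s,1-s)$. These
integrals are three norms on a space of dimension $m-1$, which gives (i).
Formula (\ref{mean}) for the midpoint of $x$ and $z$ gives
$2J(x,z)\leq D(x,y)+D(z,y)$, and (ii) follows from (i).
\end{proof}

For $U\in\cP$ and $g\in G$, set
$$L_U(g)=D(gU,U),\qquad L(g)=L_{\delta_1}(g).$$
By invariance and Lemma \ref{quasi}, we have
\begin{equation}\label{length}
L_U(gh)\leq\kappa\,\bigl(L_U(g)+L_U(h)\bigr)
\quad\text{and}\quad L_U(g^{-1})\leq\kappa\,L_U(g).
\end{equation}

\begin{lemma}\label{polar}
We have $|\Phi(g_1,\dots,g_m)-f(\delta_1)|\leq\kappa\,\max_i L(g_i)$.
In particular $\Phi$ is bounded if and only if $L$ is bounded.
\end{lemma}

\begin{proof}
After subtracting a constant, we can assume that $f(\delta_g)=0$ for all
$g$. By (\ref{mean}), the homogeneous polynomial
$f(\sum t_i\delta_{g_i})$ lies between $0$ and $\max_iL(g_i)$ on the
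simplex $t_i\geq0$, $\sum t_i=1$. So its coefficients are bounded by
$\kappa\max_iL(g_i)$. The coefficient of $t_1\cdots t_m$ is
$m!\,\Phi(g_1,\dots,g_m)$.
\end{proof}

\section{Degrees of Birational Transformations}

In this section, we prove Theorem C.1. Let $X$ and $H$ be as in the
introduction, with $d=\dim X\geq 2$.

\subsec{2.1 The Hodge function of a variety}
For $\gamma_1,\dots,\gamma_N\in\Bir\,X$, let $Y\subset X^N$ be the closure
of the image of the rational map
$x\mapsto(\gamma_1^{-1}x,\dots,\gamma_N^{-1}x)$. Let $H_{\gamma_i}$ be the
pull-back of $H$ by the $i$-th projection $Y\to X$. This projection is
birational, so $H_{\gamma_i}$ is nef and big. Therefore the intersection
number of any $d$ of these divisors is positive. By the projection
formula, it does not change when the list $\gamma_1,\dots,\gamma_N$ is
enlarged. Set
$$\Phi_X(\gamma_1,\dots,\gamma_d)=\log\,(H_{\gamma_1}\cdots H_{\gamma_d}).$$

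\begin{lemma}\label{hodge}
The function $\Phi_X$ is a Hodge function of degree $d$ on the discrete
group $\Bir\,X$.
\end{lemma}

\begin{proof}
It is clearly symmetric. It is left invariant, since $Y$ is unchanged
when all $\gamma_i$ are replaced by $\gamma\gamma_i$.

Let $H_1,\dots,H_N$ be some of the divisors $H_\gamma$, and let $Z$ be a
product of $d-2$ of them. By the Hodge index theorem, the form
$b(\alpha,\beta)=\alpha\cdot\beta\cdot Z$ has exactly one positive
eigenvalue. This holds in any characteristic, see
\cite[Section 1.6]{Laz}. Let $u$ be the positive multiple of $H_1$ with
$b(u,u)=1$. The form $\langle\,,\rangle=-b$ is positive semidefinite on
$u^\perp$. Write $H_i=a_i(u+v_i)$, with $a_i>0$ and $v_i\in u^\perp$.
Since $b(H_i,H_i)>0$, we have $\langle v_i,v_i\rangle<1$. Hence
$$\log b(H_i,H_j)=\log a_i+\log a_j-\sum_{l\geq 1}\langle v_i,v_j\rangle^l/l.$$
Each matrix $(\langle v_i,v_j\rangle^l)_{i,j}$ is positive semidefinite by
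Schur's product theorem. Thus $\sum c_ic_j\log b(H_i,H_j)\leq 0$ whenever
$\sum c_i=0$.
\end{proof}

\subsec{2.2 Proof of Theorem C.1}

\begin{MainC1}
A group $\Gamma$ with property $\cH_d$ has a bounded image in $\Bir\,X$
and in $\Aut\,K^d$.
\end{MainC1}

\begin{proof}
The pull-back of $\Phi_X$ to $\Gamma$ is a Hodge function, so it is
bounded. We have $\log\deg\gamma=\Phi_X(\gamma^{-1},1,\dots,1)$, which
proves the first assertion. The second one is the case where $X$ is
$\P^d$ over the algebraic closure of $K$.
\end{proof}

\section{An Equicontinuity Lemma}

In Sections 3 and 4, we set $n=m+1$ and $G=SL(n,F)$, where $m\geq 2$. Let
$e_1,\dots,e_n$ be the standard basis of $F^n$. Let $E_l$ be the span of
$e_1,\dots,e_l$ and let $P_l\subset G$ be its stabilizer. For $i\neq j$,
let $x_{ij}(s)$ be the elementary matrix with $(i,j)$-entry $s$.

By Gauss elimination, there is a compact neighborhood $W_0$ of $1$ whose
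elements are products of a bounded number of matrices $x_{ij}(s)$ with
$|s|\leq 2$. It is fixed from now on.

\subsec{3.1 The $\omega$-systems}
Let $\omega$ be a nonnegative function on $G$ which tends to $0$ at $1$.
An {\it $\omega$-system} consists of a Hodge function $\Phi$ of degree $m$
and of measures $z_1,\dots,z_m\in\cP$ such that

(a) $\|hz_l-z_l\|\leq\omega(h)$ for any $l$ and any $h\in P_l$, and

(b) $|\Phi|\leq 1$ on $A^m$, where $A$ is the union of the sets
$W_0\cdot\Supp z_l$.

\noindent Nothing is assumed about the effect on $z_1$ of a small element
outside $P_1$. Nevertheless, we have

\begin{lemma}\label{key}
Given $\omega$ and $\eta>0$, there is a neighborhood $V\subset W_0$ of $1$
such that
$$|\Phi(gz_1,z_2,\dots,z_m)-\Phi(z_1,z_2,\dots,z_m)|\leq\eta$$
for every $\omega$-system and every $g\in V$.
\end{lemma}

\subsec{3.2 Proof of Lemma \ref{key}}
Consider an arbitrary sequence of $\omega$-systems. Its index is omitted
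from the notation, and limits are taken along this sequence. For
$1\leq k\leq m$, set
$$\Theta_k(g_1,\dots,g_k)=\Phi(g_1z_1,\dots,g_kz_1,z_{k+1},\dots,z_m).$$
A tuple $(g_1,\dots,g_k)$ is called {\it free} if its entries lie in the
interior of $W_0$ and the vectors $g_ie_1$ are linearly independent. We
prove by descending induction on $k$ the assertion

\smallskip
$(\mathcal A_k)$\quad {\it If two sequences of $k$-tuples converge to the
same free tuple, the difference of the values of $\Theta_k$ tends to $0$.}

\smallskip\noindent
The lemma is Assertion $(\mathcal A_1)$ at the point $1$.

The function $\Theta_k$ is symmetric and the entries can be changed one
at a time. So we can assume that the two sequences are
$(g_1,g_2,\dots,g_k)$ and $(g_1',g_2,\dots,g_k)$. Set $p_i=g_ie_1$ and
$p_1'=g_1'e_1$, and let $\bar p_i$ be the limit of $p_i$.

\smallskip\noindent
{\it Step 1: the case $k=m$.} Since $m<n$, there is a sequence $h\to1$ in
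$G$ with $hp_1=p_1'$ and $hp_i=p_i$ for $i\geq 2$. By invariance
$$\Theta_m(g_1,\dots,g_m)=\Theta_m(hg_1,\dots,hg_m).$$
The elements $g_1'^{-1}hg_1$ and $g_i^{-1}hg_i$, for $i\geq 2$, lie in
$P_1$ and tend to $1$. By (a) and (b), the right side differs from
$\Theta_m(g_1',g_2,\dots,g_m)$ by $o(1)$.

\smallskip\noindent
{\it Step 2: a family of transvections.} Let $k<m$ and assume
$(\mathcal A_{k+1})$. Set
$$\phi=g_1z_1-g_1'z_1\quad\text{and}\quad
Z=(g_2z_1,\dots,g_kz_1,z_{k+2},\dots,z_m).$$
We have to show that $\Phi(\phi,z_{k+1},Z)$ tends to $0$.

As $\dim E_{k+1}>k$, there is a vector $v\in E_{k+1}$ outside the span of
$\bar p_1,\dots,\bar p_k$. Choose a convergent sequence of linear forms
$\lambda$ such that, for large indices,
$$\lambda(p_1)=1,\qquad\lambda(p_2)=\dots=\lambda(p_k)=\lambda(v)=0.$$
For $s\in F$, let $h_s\in G$ be the transvection
$p\mapsto p+s\lambda(p)v$. It fixes $p_2,\dots,p_k$. It belongs to $P_l$
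for every $l\geq k+1$, because $v\in E_l$. By (a), it moves $z_{k+1}$ and
the entries of $Z$ by an amount which tends to $0$ with $s$, uniformly
along the sequence.

Let $\epsilon>0$. Using the invariance of $\Phi$ and (b), we get for all
small enough $s$ and all large indices
\begin{equation}\label{move}
|\Phi(\phi,z_{k+1},Z)-\Phi(h_s\phi,z_{k+1},Z)|\leq\epsilon .
\end{equation}
We also take $s$ so small that the limit of $h_sg_1$ lies in the interior
of $W_0$.

\smallskip\noindent
{\it Step 3: the Cauchy-Schwarz inequality.} Let $M\geq 1$, and fix
distinct scalars $s_0,\dots,s_M$ which are small in the previous sense.
Write $h_a$ for $h_{s_a}$. For $a\neq b$, the vectors
$$\bar p_1+s_av,\ \ \bar p_1+s_bv,\ \ \bar p_2,\ \dots,\ \bar p_k$$
are linearly independent. So $(\mathcal A_{k+1})$ applies, and it gives
\begin{equation}\label{offdiag}
\Phi(h_a\phi,h_bg_1z_1,Z)\to0\quad\text{and}\quad
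\Phi(h_a\phi,h_b\phi,Z)\to0 .
\end{equation}
Set $\bar\phi=\frac1M\sum_{a=1}^Mh_a\phi$ and $y=h_0g_1z_1$. The $M$
diagonal terms $q_Z(h_a\phi,h_a\phi)$ are at most $4$ by (b). Hence
(\ref{offdiag}) implies
$$q_Z(\bar\phi,\bar\phi)\leq 4/M+o(1)\quad\text{and}\quad
\Phi(\bar\phi,y,Z)=o(1).$$
We also have $q_Z(z_{k+1}-y,z_{k+1}-y)\leq 4$. By Lemma \ref{concave}(i)
we get
$$|\Phi(\bar\phi,z_{k+1},Z)|\leq|q_Z(\bar\phi,z_{k+1}-y)|+|\Phi(\bar\phi,y,Z)|
\leq 4/\sqrt M+o(1).$$
Together with (\ref{move}), this shows that
$\limsup|\Phi(\phi,z_{k+1},Z)|\leq\epsilon+4/\sqrt M$. Since $\epsilon$
and $M$ are arbitrary, $(\mathcal A_k)$ is proved. \qed

\section{Property $\cH_m$ for $SL(m+1,F)$}

In this section, $c$ denotes various constants which depend only on $m$
and $F$.

\subsec{4.1 The rotation $\rho$}
Let $\tau\in F$ with $|\tau|\geq2$. Define $\rho\in G$ by
$$\rho\,e_i=\tau^{-1}e_{i+1}\ \text{ for }i<n,\qquad
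\rho\,e_n=(-\tau)^{n-1}e_1 .$$
Then $\rho^n=\pm1$ is central. For $1\leq l\leq m$ we have
$\rho^l=a_l\pi_l$, where $\pi_l$ is a signed permutation matrix and $a_l$
is diagonal, equal to $\tau^{n-l}$ on $e_1,\dots,e_l$ and to $\tau^{-l}$
on the other basis vectors. Let $|h|$ denote the largest absolute value
of the entries of a matrix $h$. It follows that
\begin{equation}\label{contract}
|\rho^{-l}h\rho^l-1|\leq|h-1|\quad\text{for any }h\in P_l .
\end{equation}
Let $Q$ be the compact set of all $x_{ij}(s)$ with $|s|\leq|\tau|^n$.

\begin{lemma}\label{generate}
(i) The set $Q$ generates $G$, and $Q^c$ contains $W_0$, $\rho$ and
$\rho^{-1}$.

(ii) Let $W$ be a symmetric neighborhood of $1$. If $|\tau|$ is large
enough, we have $Q\subset(W\cup\rho^{-1}W\rho)^c$.

\noindent The constant $c$ depends neither on $\tau$ nor on $W$.
\end{lemma}

\begin{proof}
Set $w_{ij}(a)=x_{ij}(a)x_{ji}(-a^{-1})x_{ij}(a)$. The monomial matrix
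$\rho$ is a product of a bounded number of matrices $w_{ij}(\pm1)$ and
$w_{ij}(\pm\tau)$. The diagonal matrices $w_{ij}(\tau)w_{ij}(-1)$
conjugate any elementary matrix into $Q$ after enough iterations. This
gives (i).

Set $\Sigma=W\cup\rho^{-1}W\rho$. There is $\delta>0$ such that $W$
contains all $x_{ij}(s)$ with $|s|\leq\delta$. For $i<n$ we have
$\rho^{-1}x_{i+1,1}(s)\rho=x_{in}(\pm\tau^ns)$. Hence $w_{in}(a)$ lies in
$\Sigma^3$ whenever $1/\delta\leq|a|\leq\delta|\tau|^n$. Fix $b\in F$ with
$|b|\geq1/\delta$. For $|\tau|$ large, $\Sigma^6$ contains
$$t_i=w_{in}(b\tau)\,w_{in}(-b),$$
the diagonal matrix with entries $\tau$ and $\tau^{-1}$ at the places $i$
and $n$. For any pair $(i,j)$, conjugation by one of the matrices
$t_l^{\pm1}$ multiplies the parameter of $x_{ij}$ by $\tau$ or $\tau^2$.
If $|\tau|\geq1/\delta$, then $n+1$ such conjugations produce any element
of $Q$ from an element of $W$.
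\end{proof}

\subsec{4.2 Decreasing the displacement}

\begin{lemma}\label{improve}
Let $\epsilon>0$. There are a compact generating set $Q\subset G$ and a
constant $M$ with the following property. For any Hodge function $\Phi$
of degree $m$, there is $U\in\cP$ such that
$$\sup_QL_U\leq\epsilon\,\sup_QL\quad\text{and}\quad
D(U,\delta_1)\leq M\sup_QL .$$
\end{lemma}

\begin{proof}
We will choose, in this order, an integer $N$, a constant $M$, some
measures $\nu_0,\dots,\nu_N$, a neighborhood $W$, and finally the scalar
$\tau$ which defines $\rho$ and $Q$. None of them depends on $\Phi$. If
$\sup_QL=0$ we take $U=\delta_1$. So we can normalize $\Phi$ by
$f(\delta_1)=0$ and $\sup_QL=1$.

\smallskip\noindent
{\it Step 1: a sequence of measures.} Each $\nu_k$ will be an absolutely
continuous probability measure supported in $W_0$. Set
$$U_1=\dots=U_m=\nu_0,\qquad U_{k+m}=\nu_k*(\rho^{1-n}U_k)
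\ \text{ for }1\leq k\leq N,$$
and
$$\Psi_k=\Phi(\rho\,U_k,\rho^2U_{k+1},\dots,\rho^mU_{k+m-1}).$$
By Lemma \ref{generate}(i), the sets $W_0\rho^l\,\Supp U_k$, for
$0\leq l\leq m$, lie in a power of $Q$ whose exponent depends only on
$N$. By (\ref{length}) and Lemma \ref{polar}, there is a constant $M$,
independent of $\tau$ and of the $\nu_k$, which bounds $L$ and $|\Phi|$
on this power. For the same reason we have $\Psi_1\leq c$. By convexity,
$D(U_k,\delta_1)\leq M$ for all $k$.

\smallskip\noindent
{\it Step 2: the choice of the $\nu_k$.} Take any $\nu_0$, and assume that
$\nu_0,\dots,\nu_{k-1}$ have been chosen. For $i<k+m$ we have
$$\|hU_i-U_i\|\leq\max_{j<k}\|h\nu_j-\nu_j\|,$$
and the right side tends to $0$ when $h\to1$. By (\ref{contract}), the
function $\Phi/M$ and the measures $z_l=\rho^lU_{k+l-1}$ form an
$\omega$-system, where $\omega$ depends only on $\nu_0,\dots,\nu_{k-1}$.
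Apply Lemma \ref{key} with $\eta=1/(MN)$, and choose $\nu_k$ supported in
the resulting neighborhood $V$. Then
$$|\Phi(\nu_k*z_1,z_2,\dots,z_m)-\Psi_k|\leq1/N .$$
Since $\rho^{m+1}=\rho^n$ is central, we have
$\nu_k*z_1=\rho^{m+1}U_{k+m}$. Thus, by symmetry and invariance,
$$\Phi(\nu_k*z_1,z_2,\dots,z_m)
=\Phi(\rho^2U_{k+1},\dots,\rho^{m+1}U_{k+m})=\Psi_{k+1}.$$
It follows that $\Psi_{N+1}\leq\Psi_1+1\leq c$.

\smallskip\noindent
{\it Step 3: a small increment.} Set $\beta_k=f(U_{k+m})-f(U_k)$. By
(\ref{mean}) we have
$$\beta_k=\int D(g\rho\,U_k,\ \nu_k*\rho\,U_k)\,d\nu_k(g)\geq0 .$$
We also have $f(\nu_0)\geq0$. So Lemma \ref{concave}(iii) gives
$$\beta_1+\dots+\beta_N\leq f(U_{N+1})+\dots+f(U_{N+m})
\leq m\Psi_{N+1}\leq c .$$
Hence there is $k\leq N$ with $\beta_k\leq c/N$. Set $U=U_k$.

\smallskip\noindent
{\it Step 4: the measure $U$ is almost invariant.} Choose a symmetric
neighborhood $W\subset W_0$ of $1$ such that, for $h\in W$ and
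$0\leq j\leq N$,
$$\|h\nu_j-\nu_j\|\leq\frac1{2mMN}\quad\text{and}\quad
\|\nu_jh-\nu_j\|\leq\frac14 .$$
Let $h\in W$. The definition of $D$ and the bound $|\Phi|\leq M$ give
$$L_U(h)\leq2mM\,\|hU-U\|\leq1/N .$$
Next let $S$ be the set of all $g$ with
$D(g\rho\,U,\nu_k*\rho\,U)\leq4\beta_k$. We have $\nu_k(S)\geq3/4$, hence
$\nu_k(Sh^{-1})\geq1/2$. So there is $g\in S$ with $gh\in S$, and Lemma
\ref{quasi} gives
$$L_U(\rho^{-1}h\rho)=D(gh\rho\,U,g\rho\,U)\leq c/N .$$
Finally choose $\tau$ as in Lemma \ref{generate}(ii). By (\ref{length}) we
get $\sup_QL_U\leq c/N$. Since $c$ does not depend on $N$, it is enough
to take $N\geq c/\epsilon$ at the start.
\end{proof}

\subsec{4.3 Boundedness}

\begin{lemma}\label{SL}
The group $SL(m+1,F)$ has property $\cH_m$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a Hodge function. Take $Q$ and $M$ as in Lemma
\ref{improve}, for $\epsilon=1/(2\kappa)$, and set $e=\sup_QL$.

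For $V\in\cP$, the function $\Phi(g_1V,\dots,g_mV)$ is again a Hodge
function, and its quasi-distance is $D(x*V,y*V)$. Applying Lemma
\ref{improve} to these functions, we obtain inductively measures
$V_0=\delta_1,V_1,V_2,\dots$ such that
$$\sup_QL_{V_j}\leq\epsilon^je\quad\text{and}\quad
D(V_{j+1},V_j)\leq M\epsilon^je .$$
By Lemma \ref{quasi}(ii), we have
$$D(V_j,\delta_1)\leq\sum_{i<j}\kappa^{i+1}D(V_{i+1},V_i)\leq2\kappa Me .$$
Let $g\in G$. Since $Q$ generates $G$, (\ref{length}) shows that
$L_{V_j}(g)$ tends to $0$. Moreover
$$L(g)\leq\kappa^2\bigl(D(\delta_1,V_j)+L_{V_j}(g)+D(V_j,\delta_1)\bigr).$$
When $j\to\infty$, we get a bound for $L(g)$ which is independent of $g$.
So $\Phi$ is bounded by Lemma \ref{polar}.
\end{proof}

\section{Simple Groups and their Lattices}

We return to the group $G=\bG(F)$ of the introduction, and we assume that
$2\leq m<n(G)$. In particular $r\geq2$.

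\subsec{5.1 The group $G$}
The next argument is the one used for length functions in \cite{Co}.

\begin{lemma}\label{simple}
The group $G$ has property $\cH_m$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a Hodge function on $G$. By Lemma \ref{SL}, the function
$L$ is bounded on the image of a nontrivial morphism $SL(m+1,F)\to G$.
Hence it is bounded on $\lambda(F^*)$, for some nontrivial cocharacter
$\lambda$ of a maximal $F$-split torus $\mathbf S$.

The relative root system is irreducible. So there are $r$ linearly
independent conjugates $\lambda_1,\dots,\lambda_r$ of $\lambda$ under the
relative Weyl group, and the subgroup
$A=\lambda_1(F^*)\cdots\lambda_r(F^*)$ is cocompact in $\mathbf S(F)$. By
the Cartan decomposition, we have $G=CAC$ for some compact set $C$. By
(\ref{length}), $L$ is bounded on $G$.
\end{proof}

\subsec{5.2 Induction of Hodge functions}
Let $\Gamma$ be a lattice in $G$. It is finitely generated by Kazhdan's
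theorem, and we denote by $|\gamma|$ a word length. Given a Borel
fundamental domain $\Omega$ for $\Gamma\backslash G$, define $[g]\in\Gamma$
by $g\in[g]\Omega$. The domain can be chosen so that
\begin{equation}\label{integrable}
\sup_{g\in C}\int_\Omega\bigl|[xg]\bigr|^\alpha\,dx<\infty
\quad\text{for any }\alpha>0\text{ and any compact set }C\subset G .
\end{equation}
This is obvious if $\Gamma$ is cocompact. In general it follows from the
undistortion of $\Gamma$ in $G$ \cite{LMR} and from the exponential decay
of the volume of the cusps, see \cite[Section 2]{Sh} and
\cite[Section 5]{dlS}.

Let $\Phi_0$ be a Hodge function of degree $m$ on $\Gamma$, with
associated functions $D_0$ and $L_0$. Cutting words into halves and using
(\ref{length}), we see that $L_0(\gamma)$ is bounded by a polynomial in
$|\gamma|$. By Lemma \ref{polar} and (\ref{integrable}), the function
$$\Phi(g_1,\dots,g_m)=\int_\Omega\Phi_0([xg_1],\dots,[xg_m])\,dx$$
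is well defined and bounded on compact sets. The integrand is a function
of $x\in\Gamma\backslash G$, so $\Phi$ is left invariant. Therefore
$\Phi$ is a Hodge function on $G$.

\begin{lemma}\label{lattice}
If $\Phi$ is bounded, then $\Phi_0$ is bounded.
\end{lemma}

\begin{proof}
Let $\sigma$ be the supremum of $f$ on the finitely supported measures in
$\cP(G)$, and choose such measures $U_j$ with $f(U_j)\geq\sigma-2^{-j}$.
For any $g$ we have $J(gU_j,U_j)\leq2^{-j}$, hence
$D(gU_j,U_j)\leq\kappa2^{-j}$.

For $x\in G$, let $u_j(x)\in\cP(\Gamma)$ be the image of $U_j$ by the map
$g\mapsto[xg]$. We have $u_j(\gamma x)=\gamma u_j(x)$, and
\begin{align*}
D(gU_j,U_j)&=\int_\Omega D_0(u_j(xg),u_j(x))\,dx,\\
D(U_j,\delta_1)&=\int_\Omega D_0(u_j(x),\delta_1)\,dx .
\end{align*}
The first integrals are summable in $j$. By Fubini's theorem,
$D_0(u_j(y),u_j(x))$ tends to $0$ for almost all $(x,y)\in\Omega\times G$.
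As $\Gamma$ is countable, almost all $(x,y)\in\Omega^2$ satisfy
$$D_0(\gamma u_j(y),u_j(x))\to0\quad\text{for every }\gamma\in\Gamma .$$
The second integrals are bounded. By Fatou's lemma, we can choose such a
pair $(x,y)$ for which
$$R=\liminf_j\bigl(D_0(u_j(x),\delta_1)+D_0(u_j(y),\delta_1)\bigr)$$
is finite. Apply Lemma \ref{quasi} to the chain
$\delta_\gamma,\ \gamma u_j(y),\ u_j(x),\ \delta_1$. We get
$L_0(\gamma)\leq\kappa^3R$ for every $\gamma$, and we conclude by Lemma
\ref{polar}.
\end{proof}

\subsec{5.3 Proofs of Theorems C.2 and A}
Lemmas \ref{simple} and \ref{lattice} give

\begin{MainC2}
If $2\leq m<n(G)$, then $G$ and its lattices have property $\cH_m$.
\end{MainC2}

For $d\geq2$, Theorem A follows from Theorems C.1 and C.2. For $d\leq1$
there is nothing to prove, because the degree is constant.

\section{The Dimension Bound}

In this section, $\Gamma$ is a lattice in $G$ and $r\geq2$.

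\subsec{6.1 Two classical theorems}
We use the following form of the regularization theorem \cite{W}. For the
algebraic structure of bounded subgroups, see also \cite{RUS}.

\begin{Weil}
Let $\Lambda\subset\Bir\,X$ be a bounded subgroup. There are a variety
$X'$ birational to $X$ and an algebraic group $\mathbf H$, acting
regularly and faithfully on $X'$, such that $\Lambda$ is conjugate to a
Zariski dense subgroup of $\mathbf H(k)$.
\end{Weil}

For a bounded subgroup of $\Aut\,k^d$ one can take $X'=k^d$, by using the
finite dimensional representation of the introduction.

We also use a consequence of superrigidity, see \cite[Ch.~VII, VIII]{Ma},
and \cite{V} in finite characteristic.

\begin{Marg}
Let $\mathbf H'$ be an adjoint simple algebraic group over $k$, and assume
that some morphism $\Gamma\to\mathbf H'(k)$ has a Zariski dense image.
Then $\ch k=\ch F$, and $\mathbf H'$ has the same absolute rank as $\bG$.
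In characteristic zero it has the same type.
\end{Marg}

\begin{lemma}\label{bounded}
Assume that $\Gamma\to\Bir\,X$ has an infinite bounded image.

(i) We have $\ch k=\ch F$ and $\dim X\geq r$.

(ii) If $G=SL(r+1,F)$, $\dim X=r$ and $\ch k=0$, then any variety $X'$ as
in Weil Theorem is isomorphic to $\P^r$.
\end{lemma}

\begin{proof}
The identity component $\mathbf H^0$ is nontrivial. It contains a dense
subgroup which is a quotient of a lattice of $G$. By Kazhdan's theorem
this subgroup has a finite abelianization, so $\mathbf H^0$ has no
nontrivial commutative quotient. Hence $\mathbf H^0$ is affine by
Chevalley's theorem, and it has an adjoint simple quotient $\mathbf H'$.

By Margulis Theorem, we have $\ch k=\ch F$ and $\mathbf H'$ has rank
$\geq r$. So $\mathbf H$ contains a torus of dimension $r$. A torus acting
faithfully on an irreducible variety has an orbit of its own dimension,
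which proves (i).

In case (ii), we have $\mathbf H'=PGL_{r+1}$. By the Levi decomposition,
$SL_{r+1}$ acts nontrivially on $X'$. A proper closed subgroup of
$SL_{r+1}$ has codimension $\geq r$, with equality only for the stabilizer
of a line or of a hyperplane. Thus some orbit is isomorphic to $\P^r$. It
is open and closed in $X'$, hence it is equal to $X'$.
\end{proof}

\subsec{6.2 Proof of Theorem B}

\begin{lemma}\label{rank}
We have $n(G)\geq r$.
\end{lemma}

\begin{proof}
By \cite[Th\'eor\`eme 7.2]{BT}, the group $\bG$ contains an $F$-split almost
simple subgroup of rank $r$. Any reduced irreducible root system of rank
$r$ has a closed subsystem of type $A_{r-1}$. For the type $F_4$ it is
found among the long roots, and in the other cases it is a subdiagram of
the Dynkin diagram.
\end{proof}

\begin{MainB1}
If $\Gamma\to\Bir\,X$ has an infinite image, then $\dim X\geq r$.
\end{MainB1}

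\begin{proof}
Otherwise we have $\dim X<n(G)$ by Lemma \ref{rank}. So the image is
bounded by Theorem A, which contradicts Lemma \ref{bounded}(i).
\end{proof}

\begin{MainB2}
Assume moreover that $G=SL(r+1,F)$, $\dim X=r$ and $\ch k=0$. Then the
action is birationally conjugate to a projective action on $\P^r$.
\end{MainB2}

\begin{proof}
Since $n(G)=r+1$, the image is bounded by Theorem A. By Lemma
\ref{bounded}(ii), it is conjugate to a subgroup of the automorphism group
of $\P^r$.
\end{proof}

\section{Consequences and Examples}

\subsec{7.1 Polynomial actions of real lattices}

\begin{CorD}
Let $\Gamma$ be a lattice in $SL(n,\R)$, with $n\geq3$, and let $K$ be any
field. If $d<n$, every morphism $\Gamma\to\Aut\,K^d$ has a finite image.
\end{CorD}

\begin{proof}
We can assume that $K$ is algebraically closed. The image is bounded by
Theorem A. If it is infinite, Lemma \ref{bounded}(i) shows that $\ch K=0$
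and $d=n-1$. Then Lemma \ref{bounded}(ii), applied to $X'=K^d$, says that
the affine space is a projective space, which is absurd.
\end{proof}

In the same way, Theorem A and Lemma \ref{bounded}(i) show that any
morphism $\Gamma\to\Bir\,X$ has a finite image when $r\geq2$,
$\dim X<n(G)$ and $\ch k\neq\ch F$.

\subsec{7.2 Optimality}
The actions of a lattice of $SL(n,\R)$ on $\P^{n-1}$ and on $\R^n$ show
that the bounds of Theorem B.1 and Corollary D are reached.

The group $SL(n,\Z)$ acts on $\P^n$ by monomial transformations of
unbounded degree. Next, let $K$ be a field containing $\F_q$, and let $t$
act on $K$ by $x\mapsto x^q$. The group $SL(n,\F_q[t])$, which is a lattice
in $SL(n,\F_q((t^{-1})))$, then acts on $K^n$ by polynomial automorphisms
of unbounded degree. So both assertions of Theorem A fail for $d=n(G)$. By
Theorem C.1 and the induction of Section 5.2, it follows that for $m\geq3$
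the group $SL(m,\R)$ does not have property $\cH_m$. Thus Lemma \ref{SL} is
optimal as well.

\end{document}
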